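\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Op}{\on{Op}}
\newcommand{\LG}{{}^L\hspace*{-0.4mm}G}

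\begin{document}

\title[Self-adjointness of quantum Hitchin Hamiltonians]{Essential self-adjointness of quantum Hitchin Hamiltonians for all simple groups and pointed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof, Frenkel and Kazhdan conjectured that the quantum Hitchin Hamiltonians on the moduli space of parabolic $G$-bundles on a complex curve, together with their adjoints, generate an essentially self-adjoint algebra whose spectrum is discrete and consists of real opers. They proved this for $SL_2$ and four points on $\mathbb P^1$. We prove it for every simple simply-connected group and every pointed curve of negative Euler characteristic. We also show that all single-valued eigenfunctions are square integrable. The analytic statements follow from a general criterion for quantum integrable systems on quotient stacks, which does not involve Hecke operators.
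\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quantum Hitchin Hamiltonians}

The analytic Langlands correspondence, proposed by Teschner \cite{Te} and by Etingof, Frenkel and Kazhdan \cite{EFK1}, relates a spectral problem on the moduli space of $G$-bundles on a complex curve to opers for the dual group $\LG$. We begin by recalling this problem.

Let $G$ be a simple simply-connected complex group, $X$ a smooth projective curve of genus ${\rm g}$, and $S\subset X$ a finite set with
$$e:=2{\rm g}-2+|S|>0.$$
Write $\Bun$ for the stack of $G$-bundles on $X$ with Borel reductions at $S$, and $d$ for its dimension. Its stable points with automorphism group $Z(G)$ form a dense open substack, which is a gerbe over a smooth variety $\Bun^\circ$. The locus $\Bun^{\rm vs}\subset\Bun^\circ$ of \emph{very stable} points, those with no nonzero nilpotent Higgs field, is open and dense.

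The main theorem of \cite{EFK1} allows imaginary twisting parameters, and we include them. Let $\mc L_1,\dots,\mc L_r$ be the line bundles on $\Bun$ attached to the pairs (point of $S$, simple root). Fix $\nu\in(i\R)^r$ and put $\mc L^\nu=\bigotimes\mc L_j^{\nu_j}$. The quantum Hitchin Hamiltonians form a commutative algebra $\C$ of global differential operators on $K^{1/2}\otimes\mc L^\nu$. Its spectrum is the affine space $\Op$ of $\LG$-opers on $X$ with regular singularities at $S$ and residues prescribed by $\nu$; see \cite{BD} and \cite[Theorem 6.1]{EFK1}. An oper $\la$ is called \emph{real} if its monodromy $\rho_\la:\pi_1(X\setminus S)\to\LG$ is isomorphic to $\ol\rho_\la$.

\subsection{Operators on $\HH$}\label{ops}

Let $\HH$ be the Hilbert space of $L^2$ sections of
$$\Omega^{1/2}_\nu=K^{1/2}\otimes\ol K^{1/2}\otimes|\mc L|^{2\nu}$$
on $\Bun^\circ$. For $c\in\C$, the transpose $c^*$ acts on $K^{1/2}\otimes\mc L^{-\nu}$, and the anti-holomorphic operator $c^\dagger=\ol{c^*}$ is the formal adjoint of $c$. Put
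$$\A=\C\otimes\C^\dagger,\qquad \A_\R=\{A\in\A\mid A^\dagger=A\}.$$
For a nonempty Zariski open set $U\subset\Bun^\circ$, let $S_U(\A)$ be the space of those $f\in\HH$ for which the distribution $A(f|_U)$ is in $L^2$ for every $A\in\A$. When $U=\Bun^\circ$, this is the \emph{Schwartz space} $S(\A)$ of \cite{EFK1}.

The three main conjectures of \cite{EFK1} (Conjectures 1.9--1.11, stated for $\nu=0$) say that every element of $\A_\R$ is essentially self-adjoint on $S(\A)$, that the joint spectrum is discrete, and that it consists of real opers.

For $\la\in\Op$, let $V_\la$ be the finite-dimensional space of smooth single-valued solutions on $\Bun^{\rm vs}$ of
\begin{equation}\label{eig}
c\psi=\la(c)\psi,\qquad c^\dagger\psi=\ol{\la(c)}\psi,\qquad c\in\C.
\end{equation}
No growth condition is imposed. The holomorphic half of \eqref{eig} defines a twisted $D$-module $\Delta_\la$ on $\Bun$, and hence a twisted local system $\mc S_\la$ on $\Bun^{\rm vs}$.

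\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G,X,S,\nu$ be as above, and let $U\subset\Bun^\circ$ be any nonempty Zariski open set.

(i) We have $S_U(\A)=S(\A)$. The elements of $\A_\R$ are essentially self-adjoint on this space, and their closures strongly commute.

(ii) Every smooth single-valued joint eigenfunction of $\A$ on $U$ lies in $S(\A)$ and satisfies \eqref{eig} for some $\la$. In particular, it is square integrable.

(iii) The set $\Sigma=\{\la\in\Op\mid V_\la\ne0\}$ is closed and discrete, and there is an orthogonal decomposition
$$\HH=\wh{\bigoplus_{\la\in\Sigma}}V_\la,\qquad V_\la\simeq\on{Hom}(\mc S_\la,\ol{\mc S}_\la).$$

(iv) Every oper in $\Sigma$ is real.
\end{theorem}

Thus the three conjectures hold in full generality. So does Conjecture 1.4 of \cite{EFK1}, with eigenfunctions taken on $\Bun^{\rm vs}$ (they need not be smooth elsewhere, see \cite{EFK3}).

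We do not prove that every real oper lies in $\Sigma$, which is Question 1.13 of \cite{EFK1}, or that the spectrum is simple. Part (iii) turns both into questions about the local systems $\mc S_\la$, with no analytic condition left; see Remark \ref{question}.

\subsection{Earlier work}

The case $G=SL_2$, $X=\mathbb P^1$, $|S|=4$ is \cite[Theorem 12.1]{EFK1}. Later work has mostly used the Hecke operators of \cite{EFK2}, for the group $PGL_2$. In genus zero, Etingof, Frenkel and Kazhdan \cite{EFK3} proved that these operators are compact. They obtained commuting normal extensions of the Hamiltonians with simple spectrum contained in the set of real opers, and proved square integrability of all single-valued eigenfunctions for $|S|\le5$. Ambrosino and Teschner \cite{AT} used separation of variables to construct eigenfunctions from real opers in genus zero. Compactness of Hecke operators was proved in genus one by Klyuev \cite{Kl}, and in all genera by Polishchuk \cite{Po}. On the dual side, Dimakis and Wentworth \cite{DW} proved that real $SL_n$-opers are discrete.

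\subsection{The method}

We show that an integrable system on a quotient stack behaves like an elliptic system on a compact manifold, given two conditions. The first is that the classical Hamiltonians satisfy the existence part of the valuative criterion of properness. The second is that orbital integrals of test half-densities are square integrable. The latter is the archimedean form of the $L^2$-property studied by Braverman, Kazhdan and Polishchuk \cite{BK,KP}. We prove it for $\Bun$ by a discrepancy computation with stable maps, in the spirit of \cite{BF}.

The main step is Theorem \ref{lattice}. It says that the quantum system is Fuchsian along every divisor at infinity, with exponents in the square integrable range. The exponents are bounded by Kashiwara's method for $b$-functions \cite{Ka1}. This excludes boundary terms on $S(\A)$. A microlocal estimate, similar to the radial estimates of \cite[Appendix E]{DZ}, then shows that deficiency spaces are finite-dimensional, and Theorem \ref{lattice} forces them to vanish. As in \cite{EFK1}, strong commutativity comes from Nelson's theorem, and reality of the opers from the Hecke eigensheaf property.

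\subsection{The structure of the paper}

Part I is geometric. Section \ref{general} states the general criterion, Theorem \ref{crit}. Sections \ref{hitchin} and \ref{L2} verify its hypotheses for $\Bun$. Part II contains the proofs of the criterion and of Theorem \ref{main}, and opens with its own outline.

\part*{Part I}

\section{Integrable systems on quotient stacks}\label{general}

\subsection{Pullbacks and lifts}

Let a connected reductive group $H$ act on a smooth irreducible quasi-projective variety $Y$ carrying equivariant line bundles $\mc L_1,\dots,\mc L_r$. Fix $\nu\in(i\R)^r$. Suppose that a dense invariant open subset of $Y$ is a principal $H$-bundle $\pi:Y_U\to U$ over a smooth variety of dimension $d$.

A volume form $\omega$ defines a half-density $|\omega|$ and a measure $|\omega|^2$. An invariant volume form $dg$ on $H$ identifies $\pi^*K_U$ with $K_Y|_{Y_U}$. So sections of $K^{1/2}\otimes\mc L^{\pm\nu}$ and of $\Omega_\nu^{1/2}$ pull back from $U$ to invariant sections on $Y_U$. The adjoint of $\pi^*$ is the orbital integral $\pi_*$, given by
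$$\pi^*\pi_*\varphi=\int_H g\varphi\,|dg|^2.$$

Let $a$ be a differential operator on $K_U^{1/2}\otimes\mc L^{\pm\nu}$. A \emph{lift} of $a$ over an open set $Y_1\subset Y$ is a regular differential operator $P$ on $Y_1$ with $P\pi^*=\pi^*a$ on $Y_1\cap Y_U$.

Let $\mc M\subset T^*Y$ be the zero set of the moment map. Over $Y_U$ it equals $Y_U\times_UT^*U$.

\subsection{The criterion}

Let $c_1,\dots,c_d$ be commuting algebraic differential operators on $K_U^{1/2}\otimes\mc L^\nu$, of orders $n_i>0$. Let $\C$ be the algebra they generate, and define $\HH$, $\A$ and $S_U(\A)$ as in Section \ref{ops}. Consider the following conditions.

\begin{itemize}
\item[(I)] There is an $H$-invariant morphism $h=(h_1,\dots,h_d):\mc M\to\CC^d$ such that, Zariski locally on $Y$, the operators $c_i$ and $c_i^*$ have lifts of order $n_i$ whose symbols restrict on $\mc M$ to $h_i$ and $(-1)^{n_i}h_i$. The cone $\mc N=h^{-1}(0)$ has dimension at most $\dim Y$.

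\item[(P)] Let $F=k((t))$ for a field $k\supset\CC$, and let $p\in\mc M(F)$ be such that $h(p)$ is integral. Then, after a finite extension of $F$, the point $p$ is $H(F)$-conjugate to an integral point of $\mc M$.

\item[(L)] For every continuous compactly supported half-density $\varphi\ge0$ on $Y$, the half-density $\pi_*\varphi$ is square integrable.
\end{itemize}

By (I), the set $U^{\rm vs}\subset U$ over which $\mc N$ is the zero section is open and dense. Over it, $T^*U\to U\times\CC^d$ is finite and surjective. For $\la\in\CC^d$, let $V_\la$ be the space of solutions of \eqref{eig} on $U^{\rm vs}$. By (L), $\pi^*f$ is locally integrable on all of $Y$ for every $f\in\HH$.

\begin{theorem}\label{crit}
Assume (I), (P) and (L), and let $U'\subset U$ be a nonempty Zariski open set.

(i) We have $S_{U'}(\A)=S_U(\A)$. The elements of $\A_\R$ are essentially self-adjoint on this space, and their closures strongly commute.

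(ii) Every smooth joint eigenfunction of $\A$ on $U'$ lies in $S_U(\A)$ and satisfies \eqref{eig} for some $\la$.

(iii) $\HH$ is the completed orthogonal sum of the spaces $V_\la$. They are finite-dimensional, and every bounded set contains only finitely many $\la$ with $V_\la\ne0$.
\end{theorem}

The proof is given in Section \ref{proofcrit}.

\section{The Hitchin system with parabolic structures}\label{hitchin}

\subsection{An atlas}\label{atlas}

Let $\tau$ be a rational coweight with $\langle\alpha_i,\tau\rangle\ge e$ for all simple roots $\alpha_i$. The $G$-bundles with Harder--Narasimhan slope at most $\tau$ form an open substack of finite type. These substacks, which also appear in \cite{DG}, exhaust the stack of $G$-bundles. We take $\tau$ large enough to include all bundles underlying points of $\Bun^\circ$.

For a finite set $D$ with $S\subset D\subset X$, let $Y'$ classify such bundles $E$ together with framings at $D$. If $D$ is large, then $Y'$ is a smooth irreducible quasi-projective variety (cf.\ \cite[Lemma 3.1]{Va}). Moreover $H^0(\on{ad}E(-D))=0$, and the tangent space is $H^1(\on{ad}E(-D))$. Put
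$$Y=Y'\times(G/B)^S,\qquad H=G^D/Z(G),\qquad U=\Bun^\circ.$$
Then $[Y/G^D]$ is open in $\Bun$. A point of $\mc M$ is a point of $Y$ together with a Higgs field $\phi\in H^0(\on{ad}E\otimes K_X(S))$ whose residues lie in the nilradicals of the given Borel subalgebras.

\subsection{Condition (I)}\label{condI}

A global differential operator on the stack is an endomorphism of the twisted $D$-module $\D_Y/\D_Y\h$, where $\h=\on{Lie}H$. It therefore has lifts over affine open sets. By the construction of \cite{BD} (see \cite[Section 6]{EFK1} and \cite[Section 1]{Zh} for level structures), $\C$ has free generators $c_1,\dots,c_d$ whose symbols $h_i$ are homogeneous coordinates on the Hitchin base. So $\mc N$ is the global nilpotent cone.

The cone $\mc N$ is isotropic \cite{G2,BKV}. We recall the argument, which applies in every genus. A nilpotent Higgs field takes values in the nilradical of some $B$-reduction of $E$. It then annihilates all deformations of that reduction which keep its relative positions with the flags at $S$. Hence $\mc N$ lies in a countable union of conormal varieties, and $\dim\mc N\le\dim Y$.

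It follows that the components of the moment map and the $h_i$ form a regular sequence. Thus the Chevalley complex $\D_Y\otimes\Lambda^\bullet\h$ is a filtered resolution of $\D_Y/\D_Y\h$, and its associated graded is a Koszul resolution. The dual of this complex is the same complex for $-\nu$. Locally, $c_i$ lifts to an endomorphism of the resolution of filtered degree $n_i$, whose associated graded is homotopic to multiplication by $h_i$. Dualizing, we see that $c_i^*$ is a global operator of order $n_i$ with symbol $(-1)^{n_i}h_i$. This proves (I).

Dualizing the Koszul complex of the endomorphisms $c_i-\la(c_i)$, as in \cite[Section 8.2]{EFK1}, we also get
\begin{equation}\label{dual}
\mathbb D\Delta_\la\simeq\Delta'_\la.
\end{equation}
Here $\Delta_\la$ and $\Delta'_\la$ are the holonomic modules on $\Bun$ defined by the relations $c=\la(c)$ and $c^*=\la(c)$, respectively.

\subsection{Condition (P)}

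We use two known facts about $K_X(S)$-valued Higgs bundles for reductive groups in characteristic zero.

(H1) A Higgs bundle has a $\phi$-invariant parabolic reduction of dominant slope whose Levi quotient is semistable \cite{DP,HZ}. An irreducible representation takes a semistable Higgs bundle to a semistable Higgs vector bundle \cite{BP}.

(H2) A semistable Higgs bundle over $F=k((t))$ with integral Hitchin invariants extends, after a finite extension of $F$, to a semistable family over the ring of integers. See \cite{Fa} and \cite[Corollary 6.21]{AHH}.

\begin{lemma}\label{gap}
If the Harder--Narasimhan slope $\sigma$ of $E$ is not $\le\tau$, then for some fundamental weight $\varpi_i$ the vector bundle associated to $E$ and $\varpi_i$ has a line subbundle of degree $>\langle\varpi_i,\tau\rangle$ which is preserved by every Higgs field.
\end{lemma}

\begin{proof}
Write $\sigma-\tau=\sum a_j\alpha_j^\vee$. Its scalar product with $\sum_{a_j>0}a_j\alpha_j^\vee$ is positive. Hence for some $i$ we have $a_i>0$ and $\langle\alpha_i,\sigma\rangle>\langle\alpha_i,\tau\rangle\ge e$. The Harder--Narasimhan reduction then induces a reduction to the maximal parabolic $P_i$. All slopes of $(\g/\mathfrak p_i)_E$ are less than $-e$, so every Higgs field preserves this reduction. Its highest weight line has degree $\langle\varpi_i,\tau\rangle+a_i$.
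\end{proof}

\begin{proposition}
The atlas of Section \ref{atlas} satisfies (P).
\end{proposition}

\begin{proof}
Let $(E,\phi)$ be the Higgs bundle over $F$ underlying $p$. We extend $F$ whenever necessary. Take the reduction given by (H1), with Levi group $L$ and slope $\sigma$. The slope of any reduction is bounded by the Harder--Narasimhan slope of $E$ (see \cite{Sch}), so $\sigma\le\tau$.

The map $\mathfrak l/\!/L\to\g/\!/G$ is finite, so the Levi quotient has integral Hitchin invariants. Extend it by (H2), and let $(E_0,\phi_0)$ be the induced family of $G$-Higgs bundles. On each fiber, the Higgs vector bundle associated to $\varpi_i$ is a direct sum of semistable ones of slopes at most $\langle\varpi_i,\sigma\rangle$. By Lemma \ref{gap}, both fibers of $E_0$ have Harder--Narasimhan slope $\le\tau$. With a choice of framing, $(E_0,\phi_0)$ is thus an integral point of the variety of Higgs fields over $Y'$.

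Conjugation by a central cocharacter of $L$ gives a family over $\mathbb A^1_F$, with fiber $(E_0,\phi_0)_F$ at $0$ and fibers isomorphic to $(E,\phi)$ elsewhere. The framing extends to a $t$-adic neighborhood of $0$, and integral points are open among $F$-points. So $(E,\phi)$ is integral for a suitable framing. The flags extend because $G/B$ is projective, and the condition on the residues is closed.
\end{proof}

\section{Square integrability of orbital integrals}\label{L2}

\begin{theorem}\label{Lthm}
The atlas of Section \ref{atlas} satisfies (L).
\end{theorem}

\subsection{Reduction to an inequality}

Put $n=\dim G/B$ and $\|g\|=\|\Lambda^n\on{Ad}g\|$ for $g\in G$. Let $\varphi_0$ be the positive half-density of norm one on $G/B$ which is invariant under a maximal compact subgroup. Its matrix coefficient is the Harish-Chandra function. This equals $\prod_{\alpha>0}\alpha(a)/\sinh\alpha(a)$ at $\exp a$, and so is $O(\|g\|^{\eps-1})$ for every $\eps>0$.

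Every $\varphi$ in (L) is dominated by some $\varphi'\otimes\varphi_0^{\otimes S}$, with $\varphi'$ compactly supported on $Y'$. Also $\|\pi_*\varphi\|^2=\int_H(g\varphi,\varphi)|dg|^2$. Consider
$$\mc R=G^D\times Y',\qquad s_1(g,y)=y,\qquad s_2(g,y)=gy.$$
Let $\omega_i$ be the wedge product of $dg$ with the pullback under $s_i$ of a local volume form on $Y'$. It suffices to show that, for small $\eps$, the measure
\begin{equation}\label{measure}
|\omega_1|\,|\omega_2|\prod_{x\in S}\|g_x\|^{\eps-1}
\end{equation}
is finite over compact subsets of $Y'\times Y'$.

Embed $\mc R$ as the complement of a simple normal crossing divisor in a smooth variety which is proper over $Y'\times Y'$. We may assume that the entries of each $\Lambda^n\on{Ad}g_x$ generate an invertible fractional ideal. Let $\OO$ be the local ring of a boundary component, with uniformizer $t$ and fraction field $F$. Let $\Theta\subset\on{Der}_\CC F$ be the lattice of \emph{logarithmic} derivations, those preserving $\OO$ and $t\OO$.

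Let $a_i$ be the valuation of $\omega_i$ on a basis of $\Theta$, and let $m_x$, $x\in D$, be the order of the pole of $\Lambda^n\on{Ad}g_x$. The measure \eqref{measure} is locally comparable to a monomial one, to which our component contributes the factor
$$|t|^{a_1+a_2+(1-\eps)\sum_{x\in S}m_x}\,|dt/t|^2.$$

The maps $s_i$ give framed bundles $E_1,E_2$ on $\mc X=X\times\on{Spec}\OO$. Their generic fibers are one bundle $E$, with two framings which differ by $g$. Let $m$ be the order of the pole of $\Lambda^n\on{ad}E_1\dashrightarrow\Lambda^n\on{ad}E_2$ along the special fiber. Restricting to $x\in D$ gives $m\ge m_x\ge0$. Some $m_x$ is positive, since otherwise $g$ would be integral and the valuation would have a center on $\mc R$. So $m>0$, and Theorem \ref{Lthm} follows from the next statement.

\begin{proposition}\label{ineq}
We have $a_1+a_2+\sum_{x\in S}m_x\ge em$.
\end{proposition}

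A finite extension of $F$ replaces $\Theta$ by its extension of scalars, and multiplies both sides by the ramification index. We make such extensions freely.

\subsection{Lattices}

Write $[\Lambda:\Lambda']$ for the relative index of two lattices. It is additive, and equals the length of $\Lambda/\Lambda'$ when $\Lambda'\subset\Lambda$.

Take a Cartan decomposition $g_x=k_1t^\gamma k_2$, so that $m_x=\sum_{\alpha>0}|\langle\alpha,\gamma\rangle|$. Differentiating it gives
\begin{equation}\label{cartan}
g_x^{-1}\xi(g_x)\in\g_\OO+\on{Ad}(g_x^{-1})\g_\OO,\qquad\xi\in\Theta.
\end{equation}
The lattice on the right contains $\g_\OO$ with index $m_x$.

The Kodaira--Spencer map identifies the space of derivations killing $g$ with $T=H^1(X_F,\on{ad}E(-D))$. This space contains the lattices
$$\Theta_0=\Theta\cap T,\qquad T_i=H^1(\mc X,\on{ad}E_i(-D)).$$
By \eqref{cartan}, $a_i\ge[T_i:\Theta_0]-\sum_{x\in D}m_x$. Since $m\ge m_x$ for $x\in D\setminus S$, Proposition \ref{ineq} follows from
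\begin{equation}\label{key}
[T_1:\Theta_0]+[T_2:\Theta_0]\ge(2{\rm g}-2+|D|)\,m+\sum_{x\in D}m_x.
\end{equation}

\subsection{A semistable model}

Give $\on{ad}E_1\oplus\on{ad}E_2$ the difference of the two Killing forms. Over $X_F$, the diagonal is a section of the bundle of maximal isotropic subspaces. Apply stable reduction to this map, and resolve the singularities of the resulting surface minimally. We obtain a birational morphism $p:\wt{\mc X}\to\mc X$ from a regular surface. Its special fiber is reduced and nodal, and consists of $X$ and trees of projective lines. By stability, a line with only one node maps nontrivially to the isotropic Grassmannian.

Put $\mc V_i=p^*\on{ad}E_i$. The isotropic subbundle of $\mc V_1\oplus\mc V_2$ is $\mc V_-=\mc V_1\cap\mc V_2$, and the quotient is $\mc V_+=\mc V_1+\mc V_2\simeq\mc V_-^\vee$. The inclusion $\mc V_-\to\mc V_+$ is symmetric. Let $Z$ be the divisor of its determinant, and let $\wt D=\sum_{x\in D}\tilde x$ be the strict transform of $D$. The multiplicity of $X$ in $Z$ is $2m$, and $Z\cdot\tilde x=2m_x$.

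Let $K$ be the relative canonical class of $\wt{\mc X}$. Logarithmic forms pull back to logarithmic forms, so
$$K+\wt D=p^*(K_X+D)+R$$
for an effective exceptional divisor $R$.

\begin{lemma}\label{nef}
We have $R\cdot(R+K+\frac12Z)\ge0$.
\end{lemma}

\begin{proof}
Let $C$ be an exceptional line with $j$ nodes. Then
$$(R+K)\cdot C\ge2K\cdot C=2j-4,\qquad \tfrac12Z\cdot C=\deg\mc V_+|_C\ge0.$$
It remains to see that this degree is at least $2$ when $j=1$. It is positive by stability. If it were $1$, then $\mc V_-|_C\simeq\OO_C(-1)\oplus\OO_C^{\dim G-1}$. The maximal isotropic subspaces parametrized by $C$ would then contain a fixed subspace of codimension one. There are only two maximal isotropic subspaces containing it, a contradiction.
\end{proof}

\subsection{Proof of \eqref{key}}

Below, $\chi$ is the alternating sum of the lengths of cohomology groups. For a vector bundle $\mc V$ on $\wt{\mc X}$ extending $\on{ad}E$, put
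$$v(\mc V)=\bigl[\on{Im}\bigl(H^1(\mc V(-\wt D))\to T\bigr):\Theta_0\bigr]+\on{length}H^1(\mc V(-\wt D))_{\rm tors}.$$
Since $Rp_*\OO(-\wt D)=\OO(-D)$, we have $v(\mc V_i)=[T_i:\Theta_0]$. The groups $H^0(\mc V(-\wt D))$ vanish, so for $\mc V\subset\mc V'$ we have $v(\mc V')-v(\mc V)=-\chi((\mc V'/\mc V)(-\wt D))$.

The sheaf $\mc Q=\mc V_+/\mc V_-=\mc V_1/\mc V_-\oplus\mc V_2/\mc V_-$ has cycle $Z$, and it is isomorphic to $\mc Ext^1(\mc Q,\OO_{\wt{\mc X}})$. Duality gives $-\chi(\mc Q)=\chi(\mc Q(K))$, that is, $\chi(\mc Q)=-\frac12K\cdot Z$. Therefore
\begin{equation}\label{RR}
\begin{split}
v(\mc V_1)+v(\mc V_2)-2v(\mc V_-)&=\tfrac12K\cdot Z+\wt D\cdot Z\\
&=(2{\rm g}-2+|D|)\,m+\sum_{x\in D}m_x+\tfrac12R\cdot Z.
\end{split}
\end{equation}

\begin{lemma}\label{KS}
We have $2v(\mc V_-)\ge R\cdot(R+K)$.
\end{lemma}

\begin{proof}
For $\xi\in\Theta_0$, let $\xi_X$ be its extension to $\mc X$ which kills the functions on $X$. Locally on the semistable surface $\wt{\mc X}$, the derivation $\xi$ also has an extension $\tilde\xi$ tangent to the special fiber and to $\wt D$. It is unique modulo $\OO(-K-\wt D)$. The difference $\tilde\xi-\xi_X$ pairs regularly with $p^*K_X(D)$, so it is a section of $\OO(-K-\wt D+R)$. The last bundle is pulled back from $X$, and hence is trivial on $R$. We obtain an $\OO$-linear map $\Theta_0\to H^0(\OO_R)$. Let $\Theta_1$ be its kernel. Since $R^1p_*\OO_{\wt{\mc X}}=0$, we have $H^1(\OO_R)=0$, and so
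$$[\Theta_0:\Theta_1]\le\chi(\OO_R)=-\tfrac12R\cdot(R+K).$$
It remains to show that $\Theta_1$ lies in the image of $H^1(\mc V_-(-\wt D))$.

If $\xi\in\Theta_1$, then $\xi_X$ itself is regular on $\wt{\mc X}$ and tangent to the special fiber. Choose local lifts $\nabla_i$ of $\xi_X$ to $p^*E_i$ which preserve the framings. Their difference is a section of $\on{ad}E$. It vanishes along $D$, because $\xi$ kills $g$. It lies in $\mc V_+$ at the generic point of each component of the special fiber, by the computation \eqref{cartan} in the local ring of that component. Since $\mc V_+$ is locally free,
$$\nabla_1-\nabla_2\in\mc V_+(-\wt D)=\mc V_1(-\wt D)+\mc V_2(-\wt D).$$
So we can adjust the local lifts to make $\nabla_1=\nabla_2$. Their differences on overlaps then form a cocycle with values in $\mc V_-(-\wt D)$, and this cocycle represents $\xi$.
\end{proof}

Formula \eqref{RR} and Lemmas \ref{nef} and \ref{KS} give \eqref{key}. This proves Proposition \ref{ineq} and Theorem \ref{Lthm}.

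\part*{Part II}

In Sections \ref{latt}--\ref{proofcrit} we prove Theorem \ref{crit}. Section \ref{latt} puts the system in Fuchsian form at infinity. Section \ref{infty} deduces decay estimates and the vanishing of boundary terms. Section \ref{distr} proves a finiteness statement for invariant distributions, and Section \ref{proofcrit} combines these results. In Section \ref{opers} we return to $\Bun$ and finish the proof of Theorem \ref{main}. Section \ref{remarks} contains some remarks.

We assume (I), (P), (L) and $d>0$, the theorem being trivial for $d=0$. Until Section \ref{end} we shrink $U$ so that it is affine, $U=U^{\rm vs}$, and the $\mc L_j$ are trivialized on $U$.

\section{Positive lattices of differential operators}\label{latt}

\subsection{The statement}

Embed $U$ in a smooth projective variety $\ol U$ as the complement of a simple normal crossing divisor. A \emph{chart} is an affine open set $W\subset\ol U$ with \'etale coordinates $z_1,\dots,z_d$ such that $W^\circ=W\cap U$ is the locus where $z=z_1\cdots z_d$ is nonzero. Some of the $z_i$ may be invertible, so finitely many charts cover $\ol U$.

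Put $\theta_i=z_i\partial_{z_i}$ and $\omega=\bigwedge dz_i/z_i$. We trivialize half-forms by $\omega^{1/2}$. Then $\C$ and $\C^*$ are subalgebras of $\D(W^\circ)$, and $\theta_i^*=-\theta_i$. We call a nonzero polynomial \emph{positive} if all its roots have positive real part.

\begin{definition}
A \emph{positive lattice} for $\C$ is a subspace $\mc E\subset\D(W^\circ)$ such that:

(a) $\mc E$ contains $1$, and is stable under left multiplication by $\OO(W)$ and the $\theta_i$, and under right multiplication by $\C$;

(b) $b(\theta_i)\mc E\subset z_i\mc E$ for all $i$ and some positive polynomial $b$;

(c) $\mc E$ is finitely generated over $\OO(W)\otimes\C$.
\end{definition}

\begin{theorem}\label{lattice}
In every chart, both $\C$ and $\C^*$ have positive lattices.
\end{theorem}

The hypotheses are symmetric under $(\C,\nu)\mapsto(\C^*,-\nu)$, so we treat $\C^*$ only.

\subsection{The $D$-module of the pullback}\label{pull}

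Cover $Y$ by finitely many affine open sets on which the $c_i$ and $c_i^*$ have lifts, and $K_Y$ and the $\mc L_j$ are trivial. Let $Y_1$ be one of them, with volume form $\omega_Y$, and put $\Gamma=Y_1\cap\pi^{-1}(W^\circ)$. In our trivializations, the pullback of holomorphic sections is the operator
$$\delta:f\mapsto\kappa\cdot(f\circ\pi),\qquad\kappa=J^{1/2}\prod_j u_j^{\nu_j},$$
where $J$ and the $u_j$ are invertible regular functions on $\Gamma$.

Let $M$ be the space of operators $f\mapsto\kappa\sum_\alpha p_\alpha\cdot(\theta^\alpha f)\circ\pi$ with $p_\alpha\in\OO(\Gamma)$. It is a left module over $\D(Y_1\times W^\circ)$ by the rule
$$P\cdot m=P\circ m,\quad P\in\D(Y_1);\qquad Q\cdot m=m\circ Q^*,\quad Q\in\D(W^\circ).$$
If $P$ is a lift of $c\in\C$, then
\begin{equation}\label{exchange}
c^*\cdot\delta=P\cdot\delta.
\end{equation}

Fix $i$, and let $W_i\subset W$ be the locus where $z_j\ne0$ for all $j\ne i$. Regard $M$ as a right $D$-module on $Y_1\times W_i$ by means of $\omega_Y\wedge\omega$. It is the direct image of $K_\Gamma\kappa$ under the affine embedding $({\rm id},\pi):\Gamma\to Y_1\times W_i$, and $\delta$ is the image of the form $\kappa\omega_Y$. In particular, $M$ is regular holonomic.

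Extend the embedding to a projective morphism $\iota:\wh\Gamma\to Y_1\times W_i$, where $\wh\Gamma$ is smooth and $\wh\Gamma\setminus\Gamma$ has simple normal crossings. Let $x_l$ be local equations of the boundary components. Then $\kappa\omega_Y$ is locally $\prod x_l^{\beta_l}$ times a generator of the logarithmic canonical bundle.

\begin{lemma}\label{beta}
We have $\on{Re}\beta_l>0$ for all $l$.
\end{lemma}

\begin{proof}
The function $f=(1+|\log|z_i||)^{-1}$ is locally square integrable on $W_i$ for the measure $|\omega|^2$. By (L), the measure $f\,|J|\,|\omega_Y|^2$ is locally finite on $\wh\Gamma$. Since $\nu$ is imaginary, a general point of $x_l=0$ gives
$$\int_0^{1/2}\frac{r^{2\on{Re}\beta_l}}{|\log r|}\,\frac{dr}r<\infty.$$
This forces $\on{Re}\beta_l>0$.
\end{proof}

Let $\D_i$ be the algebra generated by $\D(Y_1)$, $\OO(W_i)$ and $\theta_1,\dots,\theta_d$. It consists of the operators on $Y_1\times W_i$ which are logarithmic along $z_i=0$. Put $N_i=\D_i\cdot\delta\subset M$.

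\subsection{Two facts about $D$-modules}

Call a section $m$ of a holonomic right $D$-module \emph{positive along} a function $t$ if, locally, $b(-s)\,mt^s\in(mt^{s+1})\D[s]$ for some positive polynomial $b$. These sections form a term of the Kashiwara--Malgrange filtration. The compatibility of that filtration with proper direct images \cite[Section 4.8]{MS} gives the following.

(D1) Let $\iota$ be projective. If a global section of a holonomic module $\wh M$ is positive along $t\circ\iota$, then the section of $H^0\iota_+\wh M$ which it defines is positive along $t$.

The second fact concerns filtrations.

(D2) The $\D_i$-module $N_i$ has a good filtration whose associated graded module has no $z_i$-torsion.

Indeed, Ginsburg's theorem (\cite[Appendix A]{G1}, see also \cite{WZ}) says that the characteristic variety of a logarithmic lattice in a regular holonomic module is the closure of its part over the complement of the divisor. Hence all nonzero submodules of $N_i$ have characteristic varieties of the same dimension, that is, $N_i$ is pure. By \cite[A:IV.4.11]{Bj}, a pure module has a good filtration with pure associated graded module. The associated primes of the latter are the generic points of the characteristic variety, and none of them contains $z_i$.

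\begin{lemma}\label{bfun}
There is a positive polynomial $b$ with $b(\theta_i)N_i\subset z_iN_i$.
\end{lemma}

\begin{proof}
Locally on $\wh\Gamma$, we have $z_i=\prod x_l^{q_l}$ up to a unit. The monomial form $\kappa\omega_Y$ satisfies the functional equation along $z_i$ with
$$b(-s)=\prod_l\prod_{j=0}^{q_l-1}(q_ls+\beta_l+j).$$
So it is positive along $z_i$, by Lemma \ref{beta}. By (D1), so is $\delta$. As $z_i$ is a coordinate on $Y_1\times W_i$, this means that $b(\theta_i)\cdot\delta\in z_i\D_i\cdot\delta$ for some positive $b$. Finally, $\theta_i$ is central in $\D_i/z_i\D_i$.
\end{proof}

Let $\zeta_j$ be the symbol of $\theta_j$. We view symbols of operators on $W^\circ$ as functions on $\mc M|_\Gamma=\Gamma\times_UT^*U$.

\begin{lemma}\label{symb}
The symbols of those $Q\in\D(W^\circ)$ for which $Q\cdot\delta\in N_i$ lie in a finitely generated submodule of $\OO(\mc M|_\Gamma)$ over $\OO(T^*Y_1\times W_i)[\zeta_1,\dots,\zeta_d]$.
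\end{lemma}

\begin{proof}
Take the filtration $F$ of (D2), shifted so that $\delta\in F_0$. If $Q$ has order $k$, then $z_i^jQ\cdot\delta\in F_k$ for large $j$. So $Q\cdot\delta\in N_i$ implies $Q\cdot\delta\in F_k$.

Let $F'$ be the filtration of $M$ by the order of operators, so that $\on{gr}^{F'}M=\OO(\mc M|_\Gamma)\kappa$. The Rees ring of $\D_i$ is Noetherian. Hence the submodule $\bigoplus_k(F_k\cap F'_k)$ of $\bigoplus_kF_k$ is finitely generated. Its image in $\on{gr}^{F'}M$ is then finitely generated over $\on{gr}\D_i$, which is the ring in the statement. This image contains the symbol of $Q\cdot\delta$, which is $\pm\kappa$ times the symbol of $Q$.
\end{proof}

\subsection{Proof of Theorem \ref{lattice}}

Put
$$\mc E=\{Q\in\D(W^\circ)\mid Q\cdot\delta\in N_i\text{ for all }i\text{ and all }Y_1\text{ in the cover}\}.$$
Property (a) for $\C^*$ follows from \eqref{exchange}, since $Qc^*\cdot\delta=P\cdot Q\cdot\delta$. Property (b) follows from Lemma \ref{bfun}, since $z_i$ is invertible in $\D_j$ for $j\ne i$.

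For (c), it suffices to show that $\on{gr}\mc E\subset\OO(T^*W^\circ)$ is finitely generated over $\OO(W)[h]$. Let $\mc T$ be the integral closure of $\OO(W)[h]$ in $\OO(T^*W^\circ)$. It is a normal ring, finite over $\OO(W)[h]$, and $\mc T[1/z]=\OO(T^*W^\circ)$. There are finitely many height one primes of $\mc T$ containing $z$. We show that the valuation $w$ of each of them is bounded below on $\on{gr}\mc E$. Then $\on{gr}\mc E\subset z^{-k}\mc T$ for some $k$, and (c) follows.

By finiteness of $\mc T$, we have $w(z_i)>0$ for exactly one $i$. Let $F$ be the completion of $\CC(T^*U)$ at $w$. By (P), after a finite extension of $F$, the tautological point of $T^*U(F)$ lifts to an integral point $(y,\eta)$ of $\mc M$. This point lies in $T^*Y_1$ for some $Y_1$ in the cover. All elements of $\OO(T^*Y_1\times W_i)$ take integral values at it.

We claim that the $\zeta_j$ are integral too. Extend $\theta_j$ to $\OO(W)[h]$ by $\theta_j(h)=0$. It is logarithmic along $z_i=0$, so it extends to a derivation of $F$ preserving the ring of integers. On $\mc M|_\Gamma$ the two tautological one-forms agree:
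$$\sum_j\zeta_j\,dz_j/z_j=\langle\eta,dy\rangle.$$
Hence $\zeta_j=\langle\eta,\theta_j(y)\rangle$ is integral. By Lemma \ref{symb}, $w$ is bounded below on $\on{gr}\mc E$ by the least valuation at $(y,\eta)$ of finitely many generators. \qed

\section{Behavior at infinity}\label{infty}

\subsection{Positive modules}

In a chart, sections of $\Omega_\nu^{1/2}$ are functions on $W^\circ$, and the measure is $|\omega|^2$.

\begin{definition}
A \emph{positive module} is a $C^\infty(W)$-submodule $\mc F\subset C^\infty(W^\circ)$, stable under all $\theta_i$ and $\ol\theta_i$, such that:

(a) $b(\theta_i)\mc F\subset z_i\mc F$ and $b(\ol\theta_i)\mc F\subset\ol z_i\mc F$ for some positive polynomial $b$;

(b) every point of $W$ has a neighborhood on which all elements of $\mc F$ are $O(|z|^{-k})$, with the same $k$.
\end{definition}

The complex conjugate of a positive module is positive. So is the span of the products of elements of two positive modules, because the roots add by the Leibniz rule.

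\begin{lemma}\label{decay}
There is $\eps>0$ such that every element of a given positive module $\mc F$ is $O(|z|^\eps)$, locally on $W$.
\end{lemma}

\begin{proof}
Work in a small polydisc, and put $r_i=|z_i|$ for those $z_i$ which vanish at its center. The operator $r_i\partial_{r_i}=\theta_i+\ol\theta_i$ on $\mc F/(z_i\mc F+\ol z_i\mc F)$ is annihilated by a positive polynomial $b_1$. Choose $\eps>0$ below the real parts of its roots.

Suppose that all $f\in\mc F$ are $O(\prod r_j^{\gamma_j})$. Then $b_1(r_i\partial_{r_i})f=O(r_i\prod r_j^{\gamma_j})$. Integrate this Euler equation inward from the boundary of the $i$-th disc. We find that $\gamma_i$ can be replaced by $\min(\gamma_i+1,\eps)$. Starting from (b), finitely many such steps give the claim.
\end{proof}

\begin{proposition}\label{reg}
Let $f$ be an element of $S_U(\A)$, or a distribution on $U$ with $\dim\A f<\infty$. Then in every chart $\A f$ is contained in a positive module. In particular, $f$ is smooth, is $O(|z|^\eps)$, and lies in $S_U(\A)$.
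\end{proposition}

\begin{proof}
Let $\mc E$ and $\mc E'$ be positive lattices for $\C$ and $\C^*$, with finite sets of generators $Q_j$ and $Q'_l$. Let $\mc F$ be the $C^\infty(W)$-span of the distributions $Q\ol{Q'}f$ with $Q\in\mc E$, $Q'\in\mc E'$. It contains $\A f$, and it is spanned by the elements $Q_j\ol{Q'_l}Af$, $A\in\A$. It is stable under $\theta_i,\ol\theta_i$ and satisfies (a), since $\theta_iC^\infty(W)\subset z_iC^\infty(W)$ and likewise for $\ol\theta_i$. It remains to check smoothness and (b).

Use the coordinates $\log z_i$. In them, $|\omega|^2$ is Lebesgue measure and the $\theta_i$ are the coordinate derivatives. Elements of $C^\infty(W)$ have bounded derivatives of all orders over compact subsets of $W$.

If $\dim\A f<\infty$, then $\mc F$ is finitely generated. All first derivatives of the generators are combinations of the generators with smooth bounded coefficients. So the generators are smooth, and Gronwall's inequality gives (b).

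Now let $f\in S_U(\A)$, so that each $Af$ is in $L^2$. Choose $k$ which bounds the orders and the pole orders of the operators $Q_j\ol{Q'_l}$. On balls of a fixed small radius, every element of $\mc F$ has $H^{-k}$-norm $O(|z|^{-k})$. The same holds for all its derivatives, since they also lie in $\mc F$. The Sobolev embedding theorem gives smoothness and (b).

The last assertion follows from Lemma \ref{decay} and the compactness of $\ol U$.
\end{proof}

\subsection{Integration by parts}

Charts and positive modules make sense for any simple normal crossing divisor in a smooth variety. We need the next lemma in that generality.

\begin{lemma}\label{stokes}
Let $Z\subset\ol Z$ be the complement of such a divisor, and $P$ an algebraic differential operator on half-forms on $Z$. Let $f_1,f_2$ be smooth half-densities on $Z$ whose supports have relatively compact intersection in $\ol Z$. Suppose that in every chart the products $\theta^\alpha f_1\cdot\theta^\beta\ol f_2$ lie in a positive module. If the density $Pf_1\cdot\ol f_2-f_1\cdot\ol{P^\dagger f_2}$ is integrable, then its integral is zero.
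\end{lemma}

\begin{proof}
Let $\varrho$ be the squared norm of the canonical section of the boundary divisor, for some smooth metric. In a chart, $\varrho=|z|^2e^q$ with $q\in C^\infty(W)$. Let $\mc F$ be a positive module, and $\mc F_c$ the space of its elements with compact support in $W$. Put
$$I_k(s,f)=\int\varrho^sz^{-k}f\,|\omega|^2,\qquad f\in\mc F_c[s].$$
By Lemma \ref{decay}, this converges for $2\on{Re}s>k$. We claim that it extends holomorphically to a half-plane $\on{Re}s>-\eps$.

Put $D_i=\ol\theta_i+s\,\ol\theta_i(q)$. For large $\on{Re}s$, integration by parts gives $I_k(s,D_if)=-sI_k(s,f)$. The operator $D_i$ is congruent to $\ol\theta_i$ modulo $\ol z_i$, and it commutes with $\ol z_j$ for $j\ne i$. Hence $\prod_ib(D_i)f=\ol zf'$ with $f'\in\mc F_c[s]$. Since $\ol z=\varrho e^{-q}/z$, we get
$$b(-s)^{\dim Z}I_k(s,f)=I_{k+1}(s+1,e^{-q}f').$$
Each use of this identity moves the abscissa of convergence to the left by $1/2$. The factors $b(-s-j)$, $j\ge0$, do not vanish for $\on{Re}s>-\eps$. This proves the claim.

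Let $\chi$ be a smooth function with compact support in the chart. Lagrange's identity has the form
$$P(\chi f_1)\cdot\ol f_2-\chi f_1\cdot P^*\ol f_2=\sum_i\theta_i(z^{-k}v_i),\qquad v_i\in\mc F_c.$$
The integral of this expression against $\varrho^s$ equals $-s\sum_iI_k(s,(1+\theta_i(q))v_i)$. Its continuation vanishes at $s=0$. Sum over a partition of unity. We find that $\int\varrho^s(Pf_1\cdot\ol f_2-f_1\cdot\ol{P^\dagger f_2})$, which is holomorphic for $\on{Re}s>0$, tends to $0$ as $s\to0^+$. Dominated convergence finishes the proof.
\end{proof}

\begin{corollary}\label{sym}
We have $(Af_1,f_2)=(f_1,A^\dagger f_2)$ for all $A\in\A$ and $f_1,f_2\in S_U(\A)$.
\end{corollary}

\begin{proof}
For $A\in\C$, apply Proposition \ref{reg} and Lemma \ref{stokes} to $U\subset\ol U$. The general case follows because $S_U(\A)$ is stable under $\A$.
\end{proof}

\subsection{Orbital integrals}

Put $V_Y=\pi_*C_c^\infty(Y,\Omega_\nu^{1/2})$. By (L), this is a subspace of $\HH$. It contains $C_c^\infty(U,\Omega_\nu^{1/2})$.

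\begin{corollary}\label{orb}
Let $P$ and $P'$ be lifts of $c$ and $c^*$ over $Y_1$, where $c\in\C$. For $\varphi\in C_c^\infty(Y_1,\Omega_\nu^{1/2})$ we have, as distributions on $U$,
$$c^\dagger\pi_*\varphi=\pi_*P^\dagger\varphi,\qquad c\,\pi_*\varphi=\pi_*P'^*\varphi.$$
Consequently, $V_Y$ is an $\A$-submodule of $S_U(\A)$.
\end{corollary}

\begin{proof}
Let $v$ be a test section supported in $W^\circ$. Apply Lemma \ref{stokes} to $\Gamma\subset\wh\Gamma$, with $f_1=\pi^*v$ and $f_2=\varphi$. In a chart of $\wh\Gamma$, the products in question are smooth multiples of $\prod|x_l|^{2\beta_l}$. These form a positive module by Lemma \ref{beta}. Both terms are integrable by (L). We get $(\pi^*cv,\varphi)=(\pi^*v,P^\dagger\varphi)$, which is the first formula. The second is the complex conjugate of the first for $(\C^*,-\nu)$. The last statement follows by a partition of unity on $Y$.
\end{proof}

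\section{Invariant distributions}\label{distr}

\begin{lemma}\label{compact}
There is a compact set $C\subset T^*Y$ with $\mc N\subset HC$.
\end{lemma}

\begin{proof}
Choose a proper continuous semialgebraic function $r:T^*Y\to[0,\infty)$. The function $r_0(p)=\inf_{g\in H}r(gp)$ is semialgebraic. Suppose that it is unbounded on $\mc N$. Then it tends to infinity along a semialgebraic arc $p(t)\in\mc N$ as $t\to0^+$. After replacing $t$ by a power, the arc is given by convergent Laurent series. After another such replacement, (P) gives $g\in H(\CC((t)))$ with $gp$ integral. This condition is open and $H$ is smooth, so $g$ may be taken convergent. Then $r(g(t)p(t))$ is bounded, a contradiction.
\end{proof}

We identify $T^*Y$ with the real cotangent bundle of $Y$.

\begin{proposition}\label{finite}
Let $\mc K$ be a space of $H$-invariant distributional sections of $\Omega_\nu^{1/2}$ on $Y$. Suppose that for each $(y,\eta)\in\mc M\setminus\mc N$ there is a differential operator near $y$ which annihilates $\mc K$ and whose principal symbol is nonzero at $\eta$. Then $\dim\mc K<\infty$.
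\end{proposition}

\begin{proof}
Such an operator also exists for $(y,\eta)\notin\mc M$, namely a Lie derivative along $\h$.

Choose $\chi\in C_c^\infty(Y)$ equal to $1$ near the projection of $C$, and put $\|u\|_s=\|\chi u\|_{H^s}$. Since $\mc N$ contains the zero section, every orbit in $Y$ meets the projection of $C$. So for invariant $u$, the norm $\|u\|_s$ dominates the $H^s$-norm on any compact set. It is finite for $s\ll0$.

We use the standard semiclassical calculus \cite[Appendix E]{DZ}. Let $B_\hbar$ quantize a function $b\in C_c^\infty(T^*Y)$ which equals $1$ near $C$. Let $T_\hbar$ be any compactly supported and compactly microlocalized operator. We claim that
\begin{equation}\label{micro}
\|T_\hbar u\|_{L^2}\le C_T\|B_\hbar u\|_{L^2}+C_{T,N}\|u\|_{-N}
\end{equation}
for all $u\in\mc K$, $0<\hbar\le1$ and $N$, with $C_T$ independent of $N$.

By a microlocal partition of unity, we may assume that $T_\hbar$ is concentrated near one point. If the point is not in $\mc N$, an elliptic parametrix bounds $T_\hbar u$ by the second term. If it is in $\mc N$, choose $g\in H$ moving it into $C$. Since $g$ acts unitarily and fixes $u$, we have $\|T_\hbar u\|=\|gT_\hbar g^{-1}u\|$. The operator $B_\hbar$ is elliptic on the microsupport of $gT_\hbar g^{-1}$, and \eqref{micro} follows.

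Apply \eqref{micro} to $T_\hbar=B_{\hbar/2}$, which quantizes $b(y,\eta/2)$. Choose $s>0$ with $2^s>C_T$. By induction on $j$,
$$\|B_{2^{-j}}u\|_{L^2}\le C_N2^{sj}\|u\|_{-N}.$$
Now apply \eqref{micro} to the Littlewood--Paley pieces of $\chi u$ in coordinate charts. We get $\|u\|_{-s-1}\le C'_N\|u\|_{-N}$ for every $N$. Thus $\|\cdot\|_{-s-1}$ is a finite norm on $\mc K$, and it is equivalent there to $\|\cdot\|_{-s-2}$. By Rellich's theorem, $\mc K$ is finite-dimensional.
\end{proof}

\section{Proof of Theorem \ref{crit}}\label{proofcrit}

\subsection{Essential self-adjointness}

We use Nelson's theorem \cite[Theorem 5]{Ne} in the following form. Suppose that finitely many symmetric operators preserve a dense subspace and commute on it, and that the sum of their squares is essentially self-adjoint there. Then each of them is essentially self-adjoint there, and their closures strongly commute.

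\begin{proposition}\label{esa}
The elements of $\A_\R$ are essentially self-adjoint on $V_Y$, and their closures strongly commute.
\end{proposition}

\begin{proof}
Let $V'_Y$ be the space of distributions on $Y$ which annihilate $\on{Ker}\pi_*$. Its elements are $H$-invariant, and it contains $\pi^*\HH$. By Corollary \ref{orb}, $\A$ acts on $V'_Y$ by duality. Locally, $c$ acts by any lift of $c$, and $c^\dagger$ acts by the complex conjugate of any lift of $c^*$. Restriction to $Y_U$ gives an $\A$-linear map from $V'_Y$ to distributions on $U$.

Given $A_1,\dots,A_k\in\A_\R$, put
$$\Box=\sum_jA_j^2+\sum_i(c_i^\dagger c_i)^{n/n_i},$$
where $n$ is a large common multiple of the $n_i$. This is a sum of squares of elements of $\A_\R$, since $a^\dagger a=(\on{Re}a)^2+(\on{Im}a)^2$. By (I), it acts on $V'_Y$ locally by operators of order $2n$ whose symbols on $\mc M$ are proportional to $\sum|h_i|^{2n/n_i}$. So by Proposition \ref{finite}, the kernel $\mc K$ of $\Box-\zeta$ on $V'_Y$ is finite-dimensional for each $\zeta\in\CC$. It is an $\A$-module, because $\A$ is commutative.

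Let $\zeta=\pm\sqrt{-1}$, and let $f\in\HH$ be orthogonal to $(\Box-\ol\zeta)V_Y$. Then $\pi^*f\in\mc K$. So on $U$ we have $\Box f=\zeta f$ and $\dim\A f<\infty$. By Proposition \ref{reg}, $f\in S_U(\A)$. But $\Box$ is symmetric on $S_U(\A)$ by Corollary \ref{sym}, so $f=0$. Thus $\Box$ is essentially self-adjoint on $V_Y$, and Nelson's theorem applies.
\end{proof}

On $S_U(\A)$, each $A\in\A_\R$ is a symmetric extension of its restriction to $V_Y$. It is therefore essentially self-adjoint on $S_U(\A)$, with the same closure.

\subsection{Discreteness}

The $c_i$ now define strongly commuting normal operators. Let $\HH_0$ be their joint spectral subspace for a bounded subset of $\CC^d$.

\begin{proposition}\label{disc}
We have $\HH_0\subset S_U(\A)$ and $\dim\HH_0<\infty$.
\end{proposition}

\begin{proof}
For $f\in\HH_0$ and $A\in\A$, the functional $v\mapsto(Av,f)$ on test sections is bounded in $L^2$. So $f\in S_U(\A)$. By Proposition \ref{reg}, $f$ is smooth on $U$ and $f\log\varrho\in\HH$, where $\varrho$ is the function on $\ol U$ from Lemma \ref{stokes}.

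By the closed graph theorem, the unit ball of $\HH_0$ is bounded in $C^\infty(U)$, and $\|f\log\varrho\|$ is bounded on it. Since $|\log\varrho|\to\infty$ at the boundary, the unit ball is precompact in $\HH$.
\end{proof}

\subsection{End of the proof}\label{end}

We return to the original $U$. Let $U''\subset U'\subset U$ be small enough for the preceding results to apply. Clearly $S_U(\A)\subset S_{U'}(\A)\subset S_{U''}(\A)$. A test section $v$ on $U$ lies in $S_{U''}(\A)$. So Corollary \ref{sym} gives $(Av,f)=(v,A^\dagger f)$ for all $f\in S_{U''}(\A)$, whence $f\in S_U(\A)$. The three spaces therefore coincide, and (i) follows.

A smooth joint eigenfunction on $U'$ lies in $S_U(\A)$ by Proposition \ref{reg}. By Corollary \ref{sym}, the eigenvalues of $c$ and $c^\dagger$ on it are complex conjugate. This proves (ii), and shows that $V_\la$ is contained in the $\la$-eigenspace of $\HH$.

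By Proposition \ref{disc}, $\HH$ is the sum of finite-dimensional joint eigenspaces, with finitely many eigenvalues in each bounded set. Each eigenvector lies in $S_U(\A)$ and solves \eqref{eig} on $U^{\rm vs}$, where it is smooth by ellipticity. This proves (iii). \qed

\section{The spectrum and opers}\label{opers}

By Sections \ref{hitchin} and \ref{L2}, Theorem \ref{crit} applies to $\Bun$. It gives Theorem \ref{main}, except for the formula for $V_\la$ and part (iv). For these we follow the plan of \cite[Section 4]{EFK1}. That argument assumes that $\Delta_\la$ is irreducible and regular. We avoid the assumption by showing that an eigenfunction solves \eqref{eig} on the whole stack.

\subsection{From eigenfunctions to morphisms of sheaves}

We untwist $D$-modules by tensoring with $K^{-1/2}$. If $\nu\ne0$, we also pull everything back to the torus bundle over $\Bun$ on which the $\mc L_j$ are trivialized. Let $\mc P_\la$ be the de Rham complex of $\Delta_\la$. It is a perverse sheaf, and its restriction to $\Bun^{\rm vs}$ is $\mc S_\la$ up to a shift.

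A distributional solution $u$ of \eqref{eig} is the same as a $\D\otimes\ol\D$-linear pairing of $\Delta_\la$ and $\ol{\Delta'_\la}$ with values in distributions, namely $Q\otimes\ol{Q'}\mapsto Q\ol{Q'}u$. As in \cite{Ka2}, pass to de Rham complexes. The pairing then takes values in the complex of currents, which is the dualizing complex. By \eqref{dual}, we obtain a morphism $\mc P_\la\to\ol{\mc P}_\la$.

On $\Bun^{\rm vs}$ the modules are flat bundles, and this construction is a bijection between solutions and morphisms (cf.\ \cite[Proposition 2.5]{EFK1}). Hence $V_\la\simeq\on{Hom}(\mc S_\la,\ol{\mc S}_\la)$.

\begin{lemma}\label{morph}
If $\la\in\Sigma$, then $\on{Hom}(\mc P_\la,\ol{\mc P}_\la)\ne0$ on the whole stack.
\end{lemma}

\begin{proof}
Let $0\ne\psi\in V_\la$. For every atlas of Section \ref{atlas}, $\pi^*\psi$ is locally integrable on $Y$ and $H$-invariant. If $P$ is a lift of $c$, then Corollaries \ref{orb} and \ref{sym} give
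$$(\pi^*\psi,P^\dagger\varphi)=(\psi,c^\dagger\pi_*\varphi)=\la(c)(\pi^*\psi,\varphi).$$
The same argument applies to $c^\dagger$. So $\pi^*\psi$ solves \eqref{eig} on all of $Y$. The resulting morphisms are equivariant, and they are compatible with enlarging $\tau$ and $D$. Morphisms of perverse sheaves glue, so we get a morphism on $\Bun$. It is nonzero on $\Bun^{\rm vs}$.
\end{proof}

\subsection{From morphisms of sheaves to opers}

The module $\Delta_\la$ is a Hecke eigensheaf over $X\setminus S$ with eigenvalue $\la$. This is the theorem of Beilinson and Drinfeld \cite{BD}; for level structures see \cite[Section 1]{Zh} and \cite[Section 9]{Fr}. So for representations $V$ of $\LG$ there are isomorphisms
$$H_V(\mc P_\la)\simeq V_{\rho_\la}\boxtimes\mc P_\la,$$
natural in $V$ and compatible with tensor products. The geometric Satake equivalence is defined over $\R$ \cite{MV}. Hence $\ol{\mc P}_\la$ is an eigensheaf with eigenvalue $\ol\rho_\la$.

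Theorem \ref{main}(iv) now follows from Lemma \ref{morph} and the next lemma. It is a Tannakian argument of the kind used by V.~Lafforgue \cite{La}.

\begin{lemma}
Let $\mc P_1,\mc P_2$ be perverse Hecke eigensheaves with eigenvalues $\rho_1,\rho_2$. If $N=\on{Hom}(\mc P_1,\mc P_2)$ is nonzero, then $\rho_1\simeq\rho_2$.
\end{lemma}

\begin{proof}
Fix $x\in X\setminus S$. Applying $H_V$ to a morphism and restricting to $x$ gives a linear map $N\to\on{End}V\otimes N$. We view it as an element $g_V\in\on{End}V\otimes\on{End}N$. These elements are natural in $V$, and they satisfy $g_\CC=1$ and $g_{V\otimes V'}=g_Vg_{V'}$. So their matrix coefficients define a unital homomorphism $\OO(\LG)\to\on{End}N$.

The morphisms $H_V(f)$, $f\in N$, are defined over all of $X\setminus S$. Hence $g_V\rho_1(\gamma)=\rho_2(\gamma)g_V$ for every loop $\gamma$. The homomorphism therefore kills the ideal of the equations $g\rho_1(\gamma)=\rho_2(\gamma)g$ on $\LG$. Since $N\ne0$, this ideal is proper. By the Nullstellensatz, the equations have a solution.
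\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Remarks}\label{remarks}

\begin{remark}
In \cite{EFK1}, the algebra $\A$ is built from all global differential operators on $\Bun$. For $\nu=0$ these are exactly the elements of $\C$; see \cite{BD} and \cite[Remark 1.3]{Zh}. Our proof of the conjectures does not depend on this equality.

Indeed, \eqref{exchange} holds for every global operator $a$, so our lattices are stable under right multiplication by $a$ and $a^*$, respectively. By Section \ref{infty}, $a$ and $a^\dagger$ preserve $S(\A)$ and are adjoint on it. They preserve each $V_\la$, because holomorphic operators commute with anti-holomorphic ones. For the same reason, the global operators act on $V_\la$ by normal operators, each commuting with the adjoints of the others. So they have a common orthonormal eigenbasis in $S(\A)$.
\end{remark}

\begin{remark}
Let $\mc E$ be a positive lattice for $\C$. Its image in $\Delta_\la|_{W^\circ}$ is a coherent logarithmic extension over $W$. So for every oper $\la$, real or not, the connection $\Delta_\la$ on $\Bun^{\rm vs}$ has regular singularities. Its holomorphic solutions have exponents with positive real part, relative to $\omega^{1/2}$, along every divisor at infinity. For the four-point operator of \cite{EFK1} with $\nu=0$, the local solutions are asymptotic to $(dz)^{1/2}$ and $\log z\,(dz)^{1/2}$, and both exponents equal $1/2$.
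\end{remark}

\begin{remark}\label{question}
By Theorem \ref{main}(iii), the multiplicity of $\la$ in $\HH$ is $\dim\on{Hom}(\mc S_\la,\ol{\mc S}_\la)$. The geometric Langlands correspondence predicts that $\mc P_\la$ is the unique irreducible eigensheaf with eigenvalue $\rho_\la$. Whenever this holds, the multiplicity of a real oper is exactly one. For $S=\emptyset$, uniqueness of eigensheaves with irreducible eigenvalue is part of the theorem of Gaitsgory and Raskin \cite{GR}. We have not proved the corresponding statement for $S\ne\emptyset$.
\end{remark}

\end{document}
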